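\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\G{\mathbb G}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\sB{\mathsf B}
\def\sE{\mathsf E}
\def\sV{\mathsf V}
\def\bs{\mathbf s}
\def\dd{\mathrm d}
\def\Ad{\mathrm{Ad}}
\def\Exp{\mathrm{Exp}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title{The Ney--Spitzer theorem on nilpotent groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-1.5cm}

{\bf Abstract.}
We extend the theorem of Ney and Spitzer from $\Z^q$ to every finitely generated torsion-free nilpotent group. For a finitely supported irreducible random walk with drift or killing, the Green function satisfies
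$G(g)\sim C(\hat g)\,d(g)^{(D+1)/2-Q}e^{-d(g)}$
in an open dense set of directions $\hat g$. Here $d$ is a sub-Finsler distance on the asymptotic cone, $D$ is the Hirsch length and $Q$ is the growth degree. In these directions the Martin kernel tends to the exponential of the initial covector of the shortest curve. A second formula covers cut points not reached by abnormal shortest curves. On non-singular groups it covers all directions and describes the whole Martin compactification. The proof adapts an idea from Li and Zhang's solution of the Gaveau--Brockett problem: finitely many modes are split off before the saddle point method is applied.

\medskip

{\bf Significance.}
The Green function counts the expected visits of a random walk to a point, and its behavior at infinity determines the Martin boundary. On $\Z^q$ this behavior has been known since 1966. On a general nilpotent group, estimates at large-deviation distances were only logarithmic, which is too crude to compare two neighboring points. We obtain an asymptotic equivalent, with no restriction on the step and no symmetry of the walk.

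\section*{Introduction}

Ney and Spitzer \cite{NS} found the asymptotics of the Green function of a non-centered walk on $\Z^q$, and deduced that its Martin boundary is a sphere. In the same year Margulis \cite{Ma} showed that the minimal positive harmonic functions on a nilpotent group are characters. His theorem does not say which sequences converge to which harmonic functions. The problem of a geometric description on nilpotent groups is recorded by Dussaule \cite{Du} and by Dussaule and Gekhtman \cite{DG}, who also ask whether the boundary is minimal. The description of the Martin boundary of relatively hyperbolic groups in \cite{DGGP} rests on the abelian theory.

The closest results we know are the following. Hueber and M\"uller \cite{HM} treated a diffusion on the continuous Heisenberg group, where the heat kernel is explicit. The asymptotics for partitions in a rectangle \cite{MPP} can be read as a sharp estimate for one directed walk on the Heisenberg lattice. The local limit theorems of \cite{Al,DH,BB} concern the typical range of a nilpotent walk. Outside that range, the large deviation principles of \cite{BC,Ta} give the exponential rate.

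We prove the Ney--Spitzer theorem in every step, for all directions not reached by an abnormal shortest curve. The excluded set is closed and nowhere dense. It is null in step two and empty for non-singular groups. We do not treat it, and so we do not claim the homeomorphism type of the full boundary of a general nilpotent group.

Our starting point is the work of Li and Zhang \cite{LZ} on the heat kernel of step-two groups. There the saddle point may lie outside the domain of the Laplace transform. They enlarge this domain by integrating separately over finitely many auxiliary variables. We meet the same obstruction and remove it in the same way (Section~\ref{modes}), with moment inequalities in place of their Bessel identities. The expansion along a minimizer follows Ben Arous \cite{BA} and Bolthausen \cite{Bo}. Cut points are handled by Molchanov's midpoint method \cite{Mo,BBN}. Local changes of a word are used to bound characteristic functions in \cite{DH,BB}, and we need a version of this along a curve.

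\section{Preliminaries}

Let $\Gamma$ be a non-trivial finitely generated torsion-free nilpotent group of step $r$. Take Mal'cev coordinates of the second kind adapted to the lower central series of its Mal'cev completion (cf.\ \cite{CG,Pa}). Then $\Gamma=\Z^D\subset\R^D$, the identity is $o=0$, the basis vectors $e_i$ have weights $1=\omega_1\le\dots\le\omega_D=r$, and
\[
(zz')_i=z_i+z_i'+P_i(z,z').
\]
Each monomial of $P_i$ involves both $z$ and $z'$ and has weighted degree at most $\omega_i$. Put
\[
Q=\sum_i\omega_i,\qquad \kappa=Q-D/2,\qquad \delta_\rho z=(\rho^{\omega_i}z_i)_i .
\]
The coordinates of weight one form a homomorphism $z\mapsto x(z)\in\R^q$. The law $z\cdot_nz'=\delta_{1/n}(\delta_nz\,\delta_nz')$ is polynomial in $(1/n,z,z')$. At $1/n=0$ it is the law $*$ of a Carnot group $\G$, the asymptotic cone, whose $k$-th layer is spanned by the $e_i$ of weight $k$.

Let $X_v$ be the left-invariant field on $\G$ equal to $v$ at $o$. Let $J_z$ be the differential at $o$ of $y\mapsto y*z$, and set $\Xi(y,z)=J_z\Ad_y$. Both $J_ze_l-e_l$ and $\Ad_ye_l-e_l$ involve only weights greater than $\omega_l$. A control $u\in L^2([0,1];\R^q)$ defines a curve by $\gamma'=X_u(\gamma)$, $\gamma(0)=o$. The endpoint map $E(u)=\gamma(1)$ satisfies
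\[
\dd E(u)v=\int_0^1\Xi(\gamma(t),\gamma(1))\,v(t)\,dt .
\]
Weak convergence of controls implies uniform convergence of curves. The curve is \emph{abnormal} if $\dd E(u)$ is not onto, that is, if the spaces $\Ad_{\gamma(t)}\R^q$ do not span $\R^D$.

Let $\mu$ be a positive measure whose finite support $S$ generates $\Gamma$ as a semigroup. A word $w=s_1\dots s_n$ over $S$ has length $|w|=n$, product $\bar w$ and weight $\mu(w)=\prod\mu(s_j)$. The Green function, the Martin kernel and the cumulant function are
\[
G(g)=\sum_{\bar w=g}\mu(w),\qquad M(a,g)=\frac{G(a^{-1}g)}{G(g)},\qquad
\Lambda(\xi)=\log\sum_{s\in S}\mu(s)e^{\xi\cdot x(s)}.
\]
Our only further hypothesis is $\min\Lambda<0$. It holds for every probability with non-zero drift $\sum\mu(s)x(s)$, and for every measure of mass less than one.

Multiplying $\mu$ by $e^{\xi_0\cdot x}$ multiplies $G$ by the same factor. Averaging $\mu$ with the unit mass at $o$ doubles $G$. So we may and do assume that
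\[
\Lambda(0)<0,\qquad o\in S .
\]
Then $\cK=\{\Lambda\le0\}$ is a smooth strictly convex body with $0$ in its interior. With $h(v)=\max_{\xi\in\cK}\xi\cdot v$, define
\[
d(g)=\min\Big\{\int_0^1h(u)\,dt;\ E(u)=g\Big\},\qquad \hat g=\delta_{1/d(g)}g .
\]
This is a sub-Finsler distance from $o$, not necessarily symmetric. It is continuous, proper and homogeneous of degree one.

We also recall hypercontractivity \cite[Chapter 10]{OD}. Consider independent finite-valued variables whose atoms have probability bounded below. A function $V$ of them has \emph{degree at most $k$} if it is a sum of functions of at most $k$ variables each. In that case $\|V\|_P\le(CP)^{k/2}\|V\|_2$ for $P\ge2$. Taking $P=2R$ gives
\begin{equation}\label{hyp}
\PP\big(|V|>C_kR^{k/2}\|V\|_2\big)\le e^{-2R},\qquad R\ge1 .
\end{equation}

\section{Main results and their proofs}

\subsection{The abelian example and the general result}

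We first phrase the classical theorem so that it makes sense on any $\Gamma$. Values for $\Gamma=\Z^q$ are shown in brackets. Let
\begin{align*}
\cO&=\{g\ne o;\ \text{no shortest curve from $o$ to $g$ is abnormal}\}&&[=\R^q\setminus\{0\}],\\
\cS&=\{g\in\cO;\ \text{$g$ is an interior point of a shortest curve from $o$}\}&&[=\R^q\setminus\{0\}].
\end{align*}
Both sets are invariant under dilations. On $\Z^q$, where $d=h$, the following statements hold.

\medskip
(P1) The sets $\cO$ and $\cS$ are open and dense, and $\cO\setminus\cS$ is Lebesgue null. If $r\le2$, then $\cS$ has full measure.

(P2) Each $g\in\cS$ is reached by a unique shortest curve. Let $\xi(g)$ and $\xi_1(g)$ be the points of $\partial\cK$ whose outer normals are the initial and final directions of its control. Put $\upsilon=\xi_1\cdot\nabla\Lambda(\xi_1)$. Then $d$, $\xi$ and $\upsilon$ are analytic on $\cS$.

(P3) There is a positive continuous function $C$ on $\cS\cap\{d=1\}$ such that
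\begin{equation}\label{NS}
G(g)\sim G_*(g):=C(\hat g)\,d(g)^{\frac{D+1}2-Q}e^{-d(g)}\qquad
\big[=C(\hat g)\,h(g)^{-\frac{q-1}2}e^{-h(g)}\big]
\end{equation}
as $g\to\infty$ in $\Gamma$, uniformly for $\hat g$ in compact subsets of $\cS$.

(P4) With the same uniformity, $M(a,g)=e^{\xi(g)\cdot x(a)}+o(1)$ for every $a\in\Gamma$.

\begin{theo}\label{T1}
Properties (P1)--(P4) hold for every $\Gamma$ and $\mu$ as in Section~1.
\end{theo}

\subsection{Cut points and non-singular groups}

At a point of $\cO\setminus\cS$ there may be many shortest curves, or degenerate ones. Their contributions are described by the approximate midpoints
\[
\mathcal M(g)=\big\{z\in\Gamma;\ \tfrac13d(g)\le d(z)\le\tfrac23d(g),\ \ d(z)+d(z^{-1}g)\le(1+\epsilon)d(g)\big\}.
\]

\begin{theo}\label{T2}
Let $\mathcal C\subset\cO$ be compact and let $\epsilon>0$ be small enough. For large $g\in\Gamma$ with $\hat g\in\mathcal C$, the points $z$ and $z^{-1}g$ lie in $\cS$ for all $z\in\mathcal M(g)$. For every $a\in\Gamma$, uniformly in such $g\to\infty$,
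\begin{equation}\label{mid}
G(a^{-1}g)\sim\frac3{d(g)}\sum_{z\in\mathcal M(g)}e^{\xi(z)\cdot x(a)}\,\upsilon(z)\,G_*(z)\,G_*(z^{-1}g).
\end{equation}
Let $\pi_g$ be the law of $\xi(z)$ when $z\in\mathcal M(g)$ has probability proportional to $\upsilon(z)G_*(z)G_*(z^{-1}g)$. Then a sequence of such $g$ converges in the Martin compactification if and only if $\pi_g$ has a weak limit $\pi$. In that case $M(a,g)\to\int_{\partial\cK}e^{\xi\cdot x(a)}\,d\pi(\xi)$.
\end{theo}

Call $\Gamma$ \emph{non-singular} if $r=2$ and $[v,\R^q]$ is the whole second layer for each non-zero $v\in\R^q$. Lattices in Heisenberg groups of any dimension and in H-type groups are examples. No non-constant curve is abnormal in this case, so Theorem~\ref{T2} applies to every sequence that tends to infinity.

\subsection{Not every boundary point is minimal}

Proper mixtures $\pi$ do occur. The following elementary observation answers the minimality question of \cite{DG} for all our groups.

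\begin{prop}
Every point of the Martin boundary is minimal if and only if $\Gamma$ is abelian.
\end{prop}

\begin{proof}
By \cite{Ma}, the normalized minimal harmonic functions are $e^{\xi\cdot x}$, $\xi\in\partial\cK$. The abelian case is (P4). If $r\ge2$, then $g=ke_D$ is central and $x(g)=0$. The set of words with product $g$ is stable under cyclic permutations. Hence, for $k\ge1$,
\[
\sum_s\mu(s)\,x(s)\,M(s,g)=\frac1{G(g)}\sum_{\bar w=g}\mu(w)\,x(s_1)=0 .
\]
This identity passes to any limit point as $k\to\infty$. For $e^{\xi\cdot x}$ the same sum equals $\nabla\Lambda(\xi)\ne0$.
\end{proof}

\subsection{Shortest curves: proof of (P1) and (P2)}

Let $L$ be the Legendre transform of $\Lambda$, and set $\cA(T,u)=T\int_0^1L(u/T)\,dt$ for $T>0$. We have $L\ge h$, with equality exactly on $\nabla\Lambda(\partial\cK)$, and this set meets every ray once. Hence
\[
d(g)=\min\{\cA(T,u);\ E(u)=g\},\qquad g\ne o .
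\]
The \emph{minimizers} $(T,u)$ are the shortest curves, parametrized so that $u/T\in\nabla\Lambda(\partial\cK)$.

If $g_k\to g\ne o$, then minimizers for $g_k$ converge weakly along a subsequence to a minimizer for $g$. The convergence is strong in $L^2$, since the actions converge and $L$ is uniformly convex. In particular $\cO$ is open.

For $T>0$ and a covector $p$, the \emph{extremal} $\gamma_{T,p}$ is the curve whose control satisfies
\begin{equation}\label{ext}
u(t)=T\,\nabla\Lambda(\xi(t)),\qquad \xi(t)=p\,\Ad_{\gamma(t)}\big|_{\R^q}.
\end{equation}
This is an analytic differential equation for $\gamma$. It says that $u$ is critical for $\cA(T,\cdot)-\lambda\cdot E$, where $p=\lambda J_{\gamma(1)}$. By the Lagrange multiplier rule in $L^\infty$, every non-abnormal minimizer is an extremal. The quantity $\Lambda(\xi(t))$ is constant, because its derivative is $p\,\Ad_\gamma[u,u]/T$. We denote it by $\Lambda(p)$; it vanishes for minimizers. Put $\Exp(T,p)=\gamma_{T,p}(1)$.

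Let $\cQ$ be the Hessian of $\cA-\lambda\cdot E$ in $(T,u)$, a bounded form on $\R\times L^2$. A non-abnormal extremal is \emph{regular} if $\cQ$ is positive definite on $\{0\}\times\ker\dd E$. It is \emph{strongly regular} if $\cQ$ is positive definite on $\R\times\ker\dd E$.

At a regular extremal, $\partial_p\Exp$ is invertible. Indeed, let $\dot p$ be in its kernel, and let $v\in\ker\dd E$ and $\dot\lambda$ be the induced variations. Differentiating the critical point equation gives $\cQ((0,v),(0,\cdot))=\dot\lambda\cdot\dd E$. So $v=0$, then $\dot\lambda=0$, and $\dot p=0$. We can therefore solve $\Exp(T,p)=g$ for $p$ locally. The action $I(T,g)$ of the resulting extremal is analytic, and the first variation gives
\begin{equation}\label{HJ}
\partial_TI=-\Lambda(p),\qquad \nabla_gI=\lambda .
\end{equation}

\begin{lem}\label{arc}
Cut a shortest curve ending in $\cO$ into two non-trivial arcs. Each arc, translated to start at $o$, is strongly regular and is the only shortest curve to its endpoint.
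\end{lem}

\begin{proof}
The whole curve is analytic, so neither arc is abnormal. Replace one arc by any shortest curve with the same ends. The result is again an analytic extremal. It contains the other arc and has the same length, so it is the original curve.

Now give each arc its own variables $(T,u)$, and minimize the sum of the two actions with the total endpoint fixed. The Hessian of the Lagrangian is non-negative on the tangent space of the constraint. For a variation $(\dot T,v)$ of one arc with $v\in\ker\dd E$, it equals the form $\cQ$ of that arc.

Suppose $\cQ(\dot T,v)=0$. Then this variation lies in the radical of the constrained Hessian. So, with dots denoting first variations, there is a covector $\dot p$ such that on both arcs
\[
\dot\xi=\big(\dot p\,\Ad_\gamma+p\,(\dd\Ad)_\gamma\dot\gamma\big)\big|_{\R^q},\qquad\text{where }\xi=\nabla L(u/T).
\]
On the other arc $\dot\xi=0$ and $\dot\gamma=0$. That arc is not abnormal, so $\dot p=0$. On the varied arc, $\dot\gamma$ therefore solves the linearization of \eqref{ext} in $T$ alone, with $\dot\gamma(0)=0$. Hence $\dot\gamma(t)=(\dot T/T)\,t\,\gamma'(t)$. Since $\dot\gamma(1)=0$, we get $\dot T=0$, and then $v=0$.
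\end{proof}

\begin{lem}\label{nbd}
Suppose that $g_0$ has a unique minimizer $\gamma_{T_0,p_0}$ and that it is strongly regular. Then a neighborhood of $g_0$ lies in $\cS$, and (P2) holds there. Moreover $d(g)=I(T(g),g)$, where $T(g)$ is analytic, and $\partial_TI=0<\partial_T^2I$ at $T(g)$.
\end{lem}

\begin{proof}
At $(T_0,g_0)$ we have $\partial_TI=0$ and $\partial_T^2I=\cQ(1,\partial_Tu)>0$. So $\partial_TI=0$ has a unique local solution $T(g)$. By the compactness above, every minimizer for a nearby $g$ is a non-abnormal extremal with $(T,p)$ close to $(T_0,p_0)$ and $\Lambda(p)=0$. By \eqref{HJ} there is exactly one such extremal, and its duration is $T(g)$. A short prolongation of it is again such an extremal for its own endpoint, so it is shortest. Thus $g\in\cS$.
\end{proof}

Since $\cO$ is open, the two lemmas apply to every point of $\cS$. Hence $\cS$ is open and (P2) holds.

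For $\Lambda(p)=0$, let $T_c(p)$ be the supremum of those $T$ for which $\gamma_{T,p}$ is shortest. Its graph is null in the $D$-dimensional manifold $\{(T,p);\ \Lambda(p)=0\}$. The image of this graph under $\Exp$ contains $\cO\setminus\cS$, which is therefore null. In step two the endpoints of abnormal curves form a null set \cite{LMOPV}.

It remains to show that $\cO$ is dense. We follow the sub-Riemannian argument of Agrachev \cite{Ag} and Rifford--Tr\'elat \cite{RT}. Call $g\ne o$ \emph{fair} if $d-f$ has a local minimum at $g$ for some smooth $f$. Minimizing $d+k|\cdot-g'|^2$ for large $k$ shows that fair points are dense. A minimizer for a fair point locally minimizes $\cA-f\circ E$, so it satisfies \eqref{ext} with $p=\dd f(g)J_g$. In particular it is unique.

In a given open set, choose a fair point $g_0$ for which $W=\operatorname{span}\{\Ad_{\gamma(t)}\R^q\}$ has maximal dimension. Identify vectors and covectors. For the minimizer $\gamma$ of a fair point near $g_0$, consider the map $p\mapsto p\,\Ad_{\gamma(\cdot)}|_{\R^q}\in L^2$. It is uniformly bounded below on $W$, and its rank is at most $\dim W$. So its image is the image of $W$, and $p$ in \eqref{ext} can be chosen in a bounded subset of $W$. All fair points near $g_0$ thus lie in the image under $\Exp$ of a compact subset of
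\[
\{(T,p);\ p\in W,\ \Lambda(p)=0\}.
\]
This is a manifold of dimension $\dim W$, because $W\supset\R^q$. By density, the compact image contains a neighborhood of $g_0$. Hence $\dim W=D$ and $g_0\in\cO$. This proves (P1). \qed

\subsection{A new expression for the transition probabilities}\label{tilt}

Fix a regular extremal $\gamma_0=\gamma_{1,p_0}$ with endpoint $g_0$. Let $n\to\infty$, possibly along a subsequence, and let $g_n\in\Gamma$ satisfy $g:=\delta_{1/n}g_n\to g_0$. Until the end of Section~\ref{fourier}, the symbols $\gamma,u,\xi,\lambda$ refer to the nearby extremal with $T=1$ and endpoint $g$. They converge smoothly to those of $\gamma_0$.

Put $t_j=(j-\frac12)/n$. Under $\PP$, let $s_1,\dots,s_n$ be independent, with
\[
\PP(s_j=s)=\mu(s)\,e^{\xi(t_j)\cdot x(s)-\Lambda(\xi(t_j))}.
\]
Then $\EE\,x(s_j)=u(t_j)$. Define $Z_j=\delta_{1/n}(s_1\cdots s_j)$ and
\[
Y=\sqrt n\,(Z_n-g),\qquad
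H=n\lambda\cdot(Z_n-g)-\sum_{j=1}^n\xi(t_j)\cdot\big(x(s_j)-u(t_j)\big).
\]
The first term of $H$ vanishes when $\bar w=g_n$, that is, when $Y=0$. By the midpoint rule, $\sum_jL(u(t_j))=nI(1,g)+O(1/n)$. Let $m_n(g_n)$ be the total weight of the words of length $n$ with product $g_n$ and $H\le\alpha n$. Then
\begin{equation}\label{new}
m_n(g_n)=e^{-nI(1,g)+O(1/n)}\ \EE\big[e^H;\ Y=0,\ H\le\alpha n\big].
\end{equation}

\begin{prop}\label{local}
There are $\alpha,c_0>0$, independent of the sequence $(g_n)$, such that
\[
m_n(g_n)\sim c_0\,n^{-\kappa}e^{-nI(1,g)} .
\]
\end{prop}

We deduce this from two lemmas, proved in the next two subsections. Let
\[
\mathcal D_n=\{\eta\in\R^D;\ |\eta_i|\le\pi n^{\omega_i-1/2}\},\qquad
\varphi_n(\eta,\sigma)=\EE\,e^{i\eta\cdot Y+i\sigma H}.
\]

\begin{lem}\label{tail}
The pair $(Y,H)$ converges in law. The limit does not depend on $(g_n)$, and its first component is a non-degenerate centered Gaussian. There are $\alpha,\epsilon>0$, independent of $(g_n)$, such that for large $n$
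\[
\PP(H\ge R,\ |Y|\le1)\le Ce^{-(1+2\epsilon)R},\qquad 0\le R\le\alpha n .
\]
\end{lem}

\begin{lem}\label{decay}
For every $P$ there is $C_P$ such that
\[
|\varphi_n(\eta,\sigma)|\le C_P(1+|\sigma|)^{C_P}(1+|\eta|)^{-P},\qquad \eta\in\mathcal D_n,\ \sigma\in\R .
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{local}]
Since $Y_i\in n^{1/2-\omega_i}\Z$, every random variable $V$ satisfies
\begin{equation}\label{inv}
n^\kappa\,\EE[V;Y=0]=(2\pi)^{-D}\int_{\mathcal D_n}\EE[Ve^{i\eta\cdot Y}]\,d\eta .
\end{equation}
Let $\nu_n=n^\kappa\PP(H\in\cdot\,,\ Y=0)$, and take $V=e^{i\sigma H}$. By the lemmas, dominated convergence and L\'evy's theorem, $\nu_n$ converges weakly to a finite measure $\nu$ independent of $(g_n)$. Its mass is the value at $0$ of a Gaussian density, so it is positive.

Next take $V=\chi(H-R,Y)$ with $1\le R\le\alpha n$. Here $\chi$ is smooth with values in $[0,1]$, is supported in $[-1,2]\times\{|Y|\le1\}$, and equals $1$ on $[0,1]\times\{0\}$. By Lemma~\ref{tail}, the integrand in \eqref{inv} is $O(e^{-(1+2\epsilon)R})$.

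The integrand is also $O((1+|\eta|)^{-P})$, uniformly in $R$. To see this, write $\chi$ as the Fourier integral of a Schwartz function and apply Lemma~\ref{decay}. Note that $\varphi_n$ is periodic in $\eta$, and that $\eta+\eta'$ is at distance at least $|\eta|-|\eta'|$ from the lattice of periods.

A weighted geometric mean of the two bounds, with $P$ large, gives
\[
\nu_n([R,R+1])\le Ce^{-(1+\epsilon)R}.
\]
Therefore $\int_{y\le\alpha n}e^y\,d\nu_n(y)\to c_0:=\int e^y\,d\nu(y)\in(0,\infty)$, and \eqref{new} concludes the proof.
\end{proof}

\subsection{Splitting off finitely many modes: proof of Lemma~\ref{tail}}\label{modes}

\emph{Expansion of the endpoint.} On polynomials of weighted degree at most $r$, define $\Theta_sf(z)=f(z\cdot_n\delta_{1/n}s)$. The operator $\Theta_s-1$ lowers the weighted degree, and
\[
\Theta_s=1+n^{-1}X_{x(s)}+n^{-2}B_s+O(n^{-3})
\]
for fixed operators $B_s$. If $\mathbf z$ is the vector of coordinate functions, then
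\begin{equation}\label{prod}
Z_j=(\Theta_{s_1}\cdots\Theta_{s_j}\mathbf z)(o).
\end{equation}
Products of at most $n$ such factors are uniformly bounded. Similarly, let $\partial_t\Theta(\tau,t)=\Theta(\tau,t)X_{u(t)}$ with $\Theta(\tau,\tau)=1$. Then $\gamma(t)=(\Theta(0,t)\mathbf z)(o)$, and
\begin{equation}\label{dyson}
E(u+v)=\sum_{k=0}^r\int_{\tau_1<\dots<\tau_k}\big(\Theta(0,\tau_1)X_{v(\tau_1)}\Theta(\tau_1,\tau_2)\cdots X_{v(\tau_k)}\Theta(\tau_k,1)\mathbf z\big)(o)\,d\tau .
\end{equation}

In \eqref{prod}, write each factor as its mean plus a centered part. This gives $Z_n=\sum_{k=0}^rU_k$, where $U_k$ collects the terms with $k$ centered factors. We have
\[
\EE\Theta_{s_j}-\Theta\big(\tfrac{j-1}n,\tfrac jn\big)=n^{-2}\big(\EE B_{s_j}-\tfrac12X_{u(t_j)}^2\big)+O(n^{-3}).
\]
By telescoping, $\EE Z_j=\gamma(j/n)+O(1/n)$. Moreover $n(U_0-g)$ is a Riemann sum up to $o(1)$, so it has a limit that depends only on $\gamma_0$.

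For $k\ge1$, the term of $U_k$ with indices $j_1<\dots<j_k$ equals $n^{-k}$ times the integrand of \eqref{dyson}, up to $O(n^{-k-1})$. Here $\tau_i=t_{j_i}$ and $v(t_j)=x(s_j)-u(t_j)$. These terms and their errors are centered in each variable, so different index sets are orthogonal. In particular
\begin{equation}\label{Uk}
\|U_k\|_2\le Cn^{-k/2}.
\end{equation}

\emph{The modes.} Let $\Sigma(t)=\nabla^2\Lambda(\xi(t))$, and write $x(s_j)-u(t_j)=\Sigma(t_j)^{1/2}\zeta_j$. The $\zeta_j$ are independent, bounded and centered, with identity covariance. Along the limit extremal $\gamma_0$, define
\[
\sE f=\dd E(\Sigma^{1/2}f),\qquad \langle\sB f,f\rangle=\lambda\cdot\dd^2E(\Sigma^{1/2}f,\Sigma^{1/2}f).
\]
The map $\sE$ is onto. By \eqref{dyson}, the symmetric operator $\sB$ has a bounded kernel that is continuous off the diagonal. Regularity means that $\langle\sB f,f\rangle<\|f\|^2$ on $\ker\sE\setminus\{0\}$. Hence, for some $\epsilon\in(0,\frac1{10})$ and $C$,
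\begin{equation}\label{fins}
\langle\sB f,f\rangle\le(1-5\epsilon)\|f\|^2+C|\sE f|^2,\qquad f\in L^2 .
\end{equation}
Indeed, $\sB$ is compact, so otherwise a weak limit of unit vectors would satisfy $\sE f=0$ and $\langle\sB f,f\rangle\ge1\ge\|f\|^2$.

The operator $\sB$ may have eigenvalues greater than one, and then $\EE e^H$ is unbounded in $n$. This is the counterpart of a saddle point outside the initial reference set of \cite{LZ}. As in that paper, we treat finitely many modes separately.

Given $\varrho>0$, let $\sV\subset L^2$ be spanned by the rows of $\sE$ and by finitely many vector-valued polynomials. Choose enough of them that the projection $\Pi$ onto $\sV$ satisfies $\|\sB-\Pi\sB\Pi\|_{HS}\le\varrho$. Define the random element $\bs\in\sV$ by
\[
\langle f,\bs\rangle=n^{-1/2}\sum_jf(t_j)\cdot\zeta_j,\qquad f\in\sV .
\]
The expansion above gives
\begin{equation}\label{split}
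Y=\sE\bs+Y_1+\sqrt n\sum_{k\ge2}U_k,\qquad
H=\tfrac12\langle\sB\bs,\bs\rangle+H_0+H_2+n\sum_{k\ge3}\lambda\cdot U_k .
\end{equation}
Here $Y_1$ has degree at most one and $\|Y_1\|_2\to0$. The variable $H_2$ is $n\lambda\cdot U_2$ minus the off-diagonal terms $i\ne j$ of $\frac12\langle\sB\bs,\bs\rangle$. It has degree at most two, and $\|H_2\|_2^2\to\frac12\|\sB-\Pi\sB\Pi\|_{HS}^2$. Finally, $H_0$ is the sum of three terms:
\begin{itemize}
\item $n\lambda\cdot(U_0-g)$;
\item $n\lambda\cdot U_1-\sum_j\xi(t_j)\cdot(x(s_j)-u(t_j))$, which by \eqref{ext} is a sum of $n$ independent centered terms of size $O(1/n)$;
\item minus the diagonal terms of $\frac12\langle\sB\bs,\bs\rangle$.
\end{itemize}
So $|H_0|\le C_\sV$, and $H_0$ converges in probability to a constant that depends only on $\gamma_0$ and $\sV$.

By the central limit theorem, $\bs$ tends to a standard Gaussian on $\sV$. Since $\varrho$ is arbitrary, \eqref{Uk} and \eqref{split} give the asserted convergence in law.

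\emph{The tail.} Let $1\le R\le\alpha n$ with $\alpha\le1$, and let $n$ be large. By \eqref{hyp} and \eqref{Uk}, outside an event of probability $Ce^{-2R}$,
\[
|Y-\sE\bs|^2\le C\alpha R,\qquad
H\le\tfrac12\langle\sB\bs,\bs\rangle+C_\sV+C(\varrho+\sqrt\alpha)R,
\]
with $C$ independent of $\varrho$ and $\alpha$. Suppose also that $H\ge R$ and $|Y|\le1$. Take $\varrho$ and $\alpha$ small. Then \eqref{fins} gives $\|\bs\|^2\ge2(1+4\epsilon)R$ once $R$ exceeds a constant. So $\langle f,\bs\rangle\ge\sqrt{2(1+3\epsilon)R}$ for some $f$ in a fixed finite net of the unit sphere of $\sV$. By Bernstein's inequality, each of these events has probability at most
\[
\exp\Big(-\frac{(1+3\epsilon)R}{1+o(1)+C_\sV\sqrt\alpha}\Big).
\]
Decreasing $\alpha$ once more proves the lemma. \qed

\subsection{Decay of the characteristic function: proof of Lemma~\ref{decay}}\label{fourier}

We need two auxiliary facts. The first transfers non-abnormality to the higher layers.

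\begin{lem}\label{layer}
Let the covector $\beta$ have a non-zero coordinate of weight greater than $k$. Then $t\mapsto\beta\,\Xi(\gamma_0(t),g_0)e_l$ is non-constant for some $l$ with $\omega_l=k$.
\end{lem}

\begin{proof}
Suppose all these functions are constant. Let $p$ be $\beta J_{g_0}$ with its coordinates of weight at most $k$ replaced by zero. Then $p\,\Ad_{\gamma_0(t)}$ vanishes on layer $k$. If it vanishes on layer $i$, with $2\le i\le k$, then it vanishes on layer $i-1$. Indeed, for $v$ in that layer, $pv=0$ and $\frac d{dt}p\,\Ad_{\gamma_0}v=p\,\Ad_{\gamma_0}[u_0,v]=0$, where $u_0$ is the control of $\gamma_0$. So it vanishes on $\R^q$, and $p=0$ because $\gamma_0$ is not abnormal. But $J_{g_0}$ maps the span of the layers above $k$ onto itself, so this contradicts the hypothesis.
\end{proof}

\begin{lem}\label{cube}
Let $\varepsilon_j$ be independent Bernoulli variables with parameters in $[c,1-c]$. Let $\Phi=\sum_j\phi_j\varepsilon_j+W$, where $W$ is real, has degree at most $r$, and $\|W\|_2\le1$. Then, for every integer $P\ge2$,
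\[
|\EE e^{i\Phi}|\le C_P\|W\|_2^P+C_P\exp\Big(-c'\sum_j(1-\cos\phi_j)\Big).
\]
\end{lem}

\begin{proof}
Replace $e^{iW}$ by its Taylor polynomial of order $P-1$. By hypercontractivity the error is at most $C_P\|W\|_2^P$. The polynomial has $L^2$ norm at most $C_P$ and degree at most $rP$.

Let $b_j=\operatorname{Var}(e^{i\phi_j\varepsilon_j})$, which is comparable to $1-\cos\phi_j$. The squared norms of the orthogonal components of $\prod_je^{i\phi_j\varepsilon_j}$, sorted by degree, have generating function $\prod_j(1-b_j+b_jy)$. At $y=\frac12$ this shows that the part of degree at most $rP$ has squared norm at most $2^{rP}e^{-\sum b_j/2}$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

We turn to Lemma~\ref{decay}. Use the maximum norm, and put $F=\min(|\eta|,n^{1/10})$. Since $|\eta|\le\pi n^r$ and $|\varphi_n|\le1$, it suffices to show that
\begin{equation}\label{goal}
|\varphi_n(\eta,\sigma)|=O(F^{-P})\quad\text{for every $P$, when }|\sigma|\le F^{1/4}.
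\end{equation}
We may argue along a sequence of triples $(n,\eta,\sigma)$ with $F\to\infty$, and pass to subsequences.

\medskip
\emph{Step 1: choice of a layer.} Put $\theta_i=\eta_in^{1/2-\omega_i}\in[-\pi,\pi]$ and $A_k=\max_{\omega_i\ge k}|\theta_i|n^{\omega_i-k}$, with $A_{r+1}=0$. Then $A_1=|\eta|n^{-1/2}$ and $A_k\le\max(\pi,nA_{k+1})$. Let $k$ be the largest index with $A_k\ge n^{-1/3}$, or $k=1$ if there is none. With $A=A_k$ we get
\begin{equation}\label{range}
Fn^{-1/2}\le A\le n^{2/3}.
\end{equation}
Set $\beta_i=\theta_in^{\omega_i-k}$ for $\omega_i\ge k$, and $\beta_i=0$ otherwise, so that $|\beta|=A$. For $\omega_l=k$, let
\[
\psi_l(t)=\beta\,\Xi(\gamma(t),g)e_l .
\]

\emph{Step 2: changing one block.} Since $o\in S$, there are words $v_0,v_1,\dots,v_D$ of a common length $\ell$ with products $o,e_1,\dots,e_D$. Fix $l$ of weight $k$, and let $\Phi=\eta\cdot Y+\sigma H$. The \emph{block at $j$} consists of the letters $j+1,\dots,j+\ell$. Let $\partial_j\Phi$ be the value of $\Phi$ with this block set to $v_l$, minus its value with the block set to $v_0$.

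With $v_0$ in place, the rescaled endpoint is some $z=Z_n+O(1/n)$. With $v_l$ it is
\[
Z_j\cdot_n(n^{-k}e_l)\cdot_nZ_j^{-1}\cdot_nz=z+n^{-k}\big(\Xi(Z_j,Z_n)e_l+O(1/n)\big),
\]
and the coordinates of weight less than $k$ are unchanged. Put $\Delta_j=Z_j-\gamma(j/n)$. The change in $H$ is $O(1/n)$ if $k\ge2$. If $k=1$ it is $O(|\Delta_j|+|\Delta_n|+1/n)$, because $\xi(t)\cdot e_l=\lambda\,\Xi(\gamma(t),g)e_l$. Hence
\[
\partial_j\Phi=\beta\,\Xi(Z_j,Z_n)e_l+O(A/n)+O\big(|\sigma|(|\Delta_j|+|\Delta_n|+1/n)\big).
\]

Let $i<j$. By \eqref{prod}, changing one letter changes $Z_j-Z_i$ by $O(1/n)$ if its index is in $(i,j]$, and by $O((j-i)/n^2)$ otherwise. The bounded differences inequality gives $\|\Delta_j-\Delta_i\|_P\le C_P\sqrt{j-i}/n$. As $\Xi$ is polynomial and $\Delta_0=0$, we obtain
\begin{align}
\|\partial_j\Phi-\psi_l(\tfrac jn)\|_P&\le C_P(A+|\sigma|)\,n^{-1/2},\label{one}\\
\|\partial_j\Phi-\partial_i\Phi-\psi_l(\tfrac jn)+\psi_l(\tfrac in)\|_P&\le C_P\big(A\sqrt{j-i}/n+|\sigma|n^{-1/2}\big).\label{two}
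\end{align}

\emph{Step 3: conditioning.} Take a deterministic family of $m$ disjoint blocks. Call one of them \emph{free} if it equals $v_0$ or $v_l$. These events are independent, with probabilities bounded below. Let $\mathcal F$ record which blocks are free and all letters outside the free blocks. Given $\mathcal F$, the indicators $\varepsilon_j$ of $v_l$ in the free blocks are as in Lemma~\ref{cube}.

Expand $\Phi$ in products of the centered $\varepsilon_j$. The linear coefficients are $\phi_j=\EE[\partial_j\Phi\,|\,\mathcal F]$. They satisfy \eqref{one} and \eqref{two} by Jensen's inequality. Each difference in a variable $\varepsilon_j$ inserts in \eqref{prod} a factor $\Theta_{e_l}-1=O(n^{-k})$, which lowers the weighted degree. So the coefficients of order $i\ge2$ are $O((A+|\sigma|)n^{1-i})$, and they vanish for $i>r$. The non-linear part $W$ therefore has conditional norm
\begin{equation}\label{W}
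\|W\|_2\le C(A+|\sigma|)\,m/n .
\end{equation}

We now choose $l$ and the blocks so that $\|W\|_2\le CF^{-3/4}$, and so that
\begin{equation}\label{cos}
\sum_{j\ \mathrm{free}}(1-\cos\phi_j)\ge cF
\end{equation}
outside an event of probability $O(F^{-P})$ for every $P$. Lemma~\ref{cube} then gives \eqref{goal}.

\medskip
\emph{Step 4: $A$ stays bounded.} We claim that $\operatorname{dist}(\psi_l,2\pi\Z)\ge cA$ on a fixed interval, for some $l$ of weight $k$. If $A\to0$, let $\beta/A$ converge. For some $l$ the limit of $\psi_l/A$ is non-constant, by Lemma~\ref{layer}, or is a non-zero constant. If $A$ has a positive limit, let $\beta$ converge. For some $l$ the limit of $\psi_l$ is non-constant, or is a constant in $[-\pi,\pi]\setminus\{0\}$. The claim follows in both cases.

Take $m=\lceil F/A^2\rceil$ blocks with $j/n$ in that interval. By \eqref{range}, $cF\le m\le2n/F$. So the blocks fit, and \eqref{W} gives $\|W\|_2\le CF^{-3/4}$. The right side of \eqref{one} is $O(AF^{-3/4})$. Thus each $\phi_j$ is at distance at least $cA/2$ from $2\pi\Z$, except with probability $O(F^{-3P/4})$.

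At least $c_1m$ blocks are free, except with probability $e^{-cm}$. By Markov's inequality, at most $c_1m/2$ blocks violate the distance bound, except with probability $O(F^{-3P/4})$. Since $mA^2\ge F$, this gives \eqref{cos}.

\medskip
\emph{Step 5: $A\to\infty$.} Let $\beta/A$ converge. Its limit is supported on weights greater than $k$. By Lemma~\ref{layer} there are $l$ and $t_*\in(0,1)$ with $\psi_l'(t_*)/A\to b\ne0$. Also $\psi_l''=O(A)$.

Take $\lceil F\rceil$ consecutive blocks starting at $\lfloor nt_*\rfloor$. Pair the block at $j$ with the block at $j'=j+\lfloor\pi n/(|b|A)\rfloor$. All these blocks are disjoint, since $n/A\ge n^{1/3}$. Then \eqref{W} gives $\|W\|_2\le CFn^{-1/3}\le CF^{-1}$.

For each pair, $\psi_l(j'/n)-\psi_l(j/n)=\pm\pi+o(1)$, and the right side of \eqref{two} is $O(n^{-1/6})=O(F^{-1})$. So $(1-\cos\phi_j)+(1-\cos\phi_{j'})\ge1$, except with probability $O(F^{-P})$. Counting pairs of free blocks as in Step~4 gives \eqref{cos}. \qed

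\subsection{Proof of (P3), (P4) and Theorem~\ref{T2}}

Fix a scale $N$. For a word $w$ of length $n$, set $T_w=n/N$, and set $u_w=T_w\,x(s_j)$ on $[\frac{j-1}n,\frac jn)$. Suppose $T_w$ is bounded. By \eqref{prod} at scale $N$, the point $\delta_{1/N}(s_1\cdots s_j)$ is then within $O(1/N)$ of the curve of $u_w$ at time $j/n$. Controls now carry the weak topology. The next lemma is a form of Mogulskii's upper bound (cf.\ \cite[\S5.1]{DZ}).

\begin{lem}\label{ldp}
Let $g_0\ne o$, and let $\cU$ be an open neighborhood of the set of its minimizers. There is $c>0$ such that, for large $N$, the sum of $(|w|+1)\mu(w)$ over the words with $|\delta_{1/N}\bar w-g_0|\le c$ and $(T_w,u_w)\notin\cU$ is at most $e^{-N(d(g_0)+c)}$.
\end{lem}

\begin{proof}
Since $\Lambda(0)<0$, we may discard the words with $T_w$ above a large constant. Since $g_0\ne o$, $T_w$ is also bounded below. The remaining pairs lie in a compact metrizable set $\mathcal X$. By lower semicontinuity, if $c$ is small then $\cA>d(g_0)+2c$ on the compact set
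\[
\{(T,u)\in\mathcal X\setminus\cU;\ |E(u)-g_0|\le2c\}.
\]
Now $\cA(T,u)$ is the supremum of $\int_0^1(f\cdot u-T\Lambda(f))\,dt$ over Lipschitz $f:[0,1]\to\R^q$. So this set is covered by finitely many open sets, on each of which one such integral exceeds $d(g_0)+2c$. For each $f$ and each $n$,
\[
\sum_{|w|=n}\mu(w)\exp\sum_j\big(f(t_j)\cdot x(s_j)-\Lambda(f(t_j))\big)=1 .
\]
The exponent is $N\int_0^1(f\cdot u_w-T_w\Lambda(f))\,dt+O(1)$. Summing over the cover and over the $O(N)$ lengths proves the lemma.
\end{proof}

\begin{proof}[Proof of (P3)]
Let $g\to\infty$ in $\Gamma$ with $\hat g\to g_0\in\cS$, and put $N=d(g)$. Let $(T_0,u_0)$ be the minimizer for $g_0$. The map $(T,u)\mapsto(1,u/T)$ preserves regular extremals, dilates the endpoint by $1/T$, and divides the action by $T$. So Proposition~\ref{local} gives
\[
m_n(g)\sim c_0(NT_0)^{-\kappa}e^{-NI(n/N,\hat g)},
\]
uniformly for $|n/N-T_0|\le\epsilon_N$, whenever $\epsilon_N\to0$.

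By Lemma~\ref{ldp}, we can let neighborhoods $\cU_N$ shrink to $(T_0,u_0)$ so slowly that the words with product $g$ outside $\cU_N$ weigh at most $e^{-N-\sqrt N}$. The words with product $g$ inside $\cU_N$ have $H=o(n)$, by the definition of $H$. They are therefore counted in $m_n(g)$. If $\epsilon_N\to0$ slowly enough, Lemma~\ref{nbd} and Laplace's method give
\[
G(g)=\sum_{|n/N-T_0|\le\epsilon_N}m_n(g)+O(e^{-N-\sqrt N})\sim C(g_0)\,N^{\frac12-\kappa}e^{-N},
\]
where
\[
C(g_0)=c_0\,T_0^{-\kappa}\sqrt{2\pi/\partial_T^2I(T_0,g_0)} .
\]
Every $g_0\in\cS\cap\{d=1\}$ is the limit of such a sequence, and the formula holds along all of them. A diagonal argument shows that $C$ is continuous and that \eqref{NS} is locally uniform.
\end{proof}

\begin{proof}[Proof of (P4)]
We have $\delta_{1/N}(a^{-1}g)=\hat g-N^{-1}J_{\hat g}\,x(a)+O(N^{-2})$. By \eqref{HJ} and Lemma~\ref{nbd}, $\nabla d=\lambda$. By \eqref{ext} at $t=0$, it follows that $d(g)-d(a^{-1}g)=\xi(g)\cdot x(a)+O(1/N)$. Now apply (P3) at $g$ and at $a^{-1}g$. This completes the proof of Theorem~\ref{T1}.
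\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $g_0\in\mathcal C\cap\{d=1\}$, and let $z_0$ lie on a shortest curve to $g_0$, with $\frac13\le d(z_0)\le\frac23$. By Lemmas~\ref{arc} and~\ref{nbd}, the points $z_0$ and $z_0^{-1}*g_0$ lie in $\cS$. The set of all such points is compact. Put $N=d(g)$. For small $\epsilon$ and large $N$, the points $\delta_{1/N}z$ and $\delta_{1/N}(z^{-1}g)$ with $z\in\mathcal M(g)$ therefore stay in a compact subset of $\cS$.

We may assume that $\hat g\to g_0$. Put $\chi=3\upsilon/N$ on $\mathcal M(g)$, and $\chi=0$ elsewhere. Cutting a word at each of its positions gives
\begin{equation}\label{cut}
\sum_z\chi(z)\,G(a^{-1}z)\,G(z^{-1}g)=\sum_{\bar w=a^{-1}g}\mu(w)\sum_{j=0}^{|w|}\chi(as_1\cdots s_j).
\end{equation}
By (P3) and (P4), the left side is equivalent to the right side of \eqref{mid}. A single term near a midpoint shows that it is at least $e^{-N-o(N)}$.

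Along a minimizer for $g_0$ we have $\frac d{dt}d(\gamma(t))=T\upsilon(\gamma(t))$. If $(T_w,u_w)$ tends to this minimizer, the inner sum in \eqref{cut} thus tends to
\[
3\int_0^1T\,\upsilon(\gamma(t))\,\mathbf 1_{\{1/3\le d(\gamma(t))\le2/3\}}\,dt=1 .
\]
By compactness, for large $N$ the inner sum is as close to $1$ as we wish on a small neighborhood of the minimizers. By Lemma~\ref{ldp}, the other words contribute $O(e^{-N(1+c)})$ both to \eqref{cut} and to $G(a^{-1}g)$. This proves \eqref{mid}.

Dividing by the case $a=o$ gives $M(a,g)=\int e^{\xi\cdot x(a)}d\pi_g+o(1)$. The functions $\xi\mapsto e^{\xi\cdot x}$, $x\in\Z^q$, span a dense subalgebra of the continuous functions on $\partial\cK$. The last assertion follows.
\end{proof}

\section{Other related results}

\subsection{Sharp local large deviations}

Suppose that the regular extremal of Section~\ref{tilt} is the only minimizer of $\cA(1,\cdot)$ on $E^{-1}(g_0)$. The proof of Lemma~\ref{ldp}, with $N=n$ and $T=1$, shows that words with $H>\alpha n$ are exponentially negligible. Proposition~\ref{local} then gives, in every step,
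\[
\mu^{*n}(g_n)\sim c_0\,n^{\frac D2-Q}\,e^{-nI(1,\delta_{1/n}g_n)},\qquad \delta_{1/n}g_n\to g_0 .
\]

\subsection{Abnormal directions}

Some restriction on the direction is necessary in (P3). Take the product of $\Z$ with the three-dimensional Heisenberg lattice, so that $Q=5$ and $D=4$. Consider a probability with drift along $\Z$ only, before the normalizations of Section~1. The walk spends an expected time of order $N$ in a box at distance of order $N$ whose sides are of order $N,\sqrt N,\sqrt N,N$. So $G\ge cN^{-2}$ somewhere in that box. Formula \eqref{NS} with a bounded $C$ would give $O(N^{-5/2})$ there. The shortest curve in the drift direction is abnormal, and the asymptotics in such directions remain open.

\end{document}
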